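\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\def\AA{\mathfrak A}
\def\BB{\mathfrak B}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\C{\mathcal C}
\def\D{\mathcal D}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\H{\mathcal H}
\def\K{\mathcal K}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\P{\mathcal P}
\def\Q{\mathcal Q}
\def\R{\mathcal R}
\def\Z{\mathcal Z}
\def\otime{\bar\otimes}
\def\Ex{\mathbb E}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Emb}{Emb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{On maximal injective subalgebras of infinite factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\M$ be a non-injective factor of type $II_\infty$ or $III$ with
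separable predual. Then every diffuse injective von Neumann algebra with
separable predual, of whatever type, is isomorphic to a maximal injective
subalgebra of $\M$, and a generic embedding has this property. Moreover, $\M$
has an abelian maximal injective subalgebra with normal conditional
expectation. Thus Kadison's question on self-adjoint operators in hyperfinite
subfactors has a negative answer in every non-injective factor with separable
predual. We also determine the minimal injective extensions of these factors
up to isomorphism.
\end{abstract}

\vskip1.0cm
\centerline{{\Large\bf Introduction}}
\bigskip

A von Neumann algebra on a Hilbert space $\H$ is \emph{injective} if it is
the range of a norm one projection from $\B(\H)$. By the work of
A.~Connes~\cite{Co2}, W.~Krieger and U.~Haagerup~\cite{Ha3}, the injective
factors with separable predual are hyperfinite and are completely classified.
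Every von Neumann algebra has maximal injective subalgebras, and one would
like to know which members of this well understood class appear in this way
inside a given factor.

In 1967, R.~Kadison~\cite{Ka} asked whether every self-adjoint operator of a
$II_1$ factor belongs to a hyperfinite subfactor. S.~Popa~\cite{Po2} found
that the answer is no: a generator of a free group generates a maximal
injective subalgebra of the group factor. L.~Ge~\cite{Ge} realized all diffuse
injective algebras as maximal injective subalgebras of suitable free products.
Further examples were given by J.~Shen~\cite{Sh}, by Cameron, Fang,
Ravichandran and White~\cite{CFRW} and by Boutonnet and Carderi~\cite{BC}, and,
for free products of arbitrary type, by Houdayer and Ueda~\cite{HU} and by
Boutonnet and Houdayer~\cite{BH}. J.~Fang~\cite{Fa} studied Popa's question on
tensor products of maximal injective subalgebras through the dual notion of a
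minimal injective extension. For separable $II_1$ factors that question has now
been settled by Cui and Ma~\cite{CM}.

All these examples depend on a special form of the ambient factor. Whether an
\emph{arbitrary} non-injective $II_1$ factor has an abelian maximal injective
subalgebra is recorded as open in \cite[6.1]{Fa}. For infinite factors there
are two further difficulties. A subalgebra may have any type, and an
intermediate injective algebra need not be the range of a normal conditional
expectation. The closest general results concern weaker properties. Singular
maximal abelian subalgebras (masas) exist in all continuous factors, by
Popa~\cite{Po3}, Houdayer and Popa~\cite{HP} and the recent solution of the
bicentralizer problem~\cite{HM}. Every continuous factor also contains an
irreducible copy of the hyperfinite $II_1$ factor $\R$, by Popa~\cite{Po4}.

Here we determine the isomorphism classes of maximal injective subalgebras of
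all infinite factors. All von Neumann algebras in this paper have separable
predual, and subalgebras and embeddings are unital. Our main result
(Theorem~\ref{main}) is as follows. \emph{If $\M$ is a non-injective infinite
factor and $\BB$ is a diffuse injective von Neumann algebra, then a generic
normal embedding of $\BB$ into $\M$ has maximal injective range.} No other
algebra can be maximal injective in $\M$, so the list does not depend on $\M$.
For instance, every non-injective $II_\infty$ factor contains each injective
factor of type $III$ as a maximal injective subalgebra. We also prove that
\emph{every non-injective factor has a maximal injective masa which is the
range of a faithful normal conditional expectation} (Theorem~\ref{masa}), and
that \emph{the minimal injective extensions of a non-injective factor are, up
to isomorphism, the diffuse properly infinite injective algebras}
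(Corollary~\ref{ext}).

As in Popa's constructions of masas~\cite{Po1,Po3}, we refine finite
partitions of the identity one step at a time. Suppose that some injective
algebra containing the current partition still detects a given normal
functional. We replace it by a finite-dimensional algebra which is almost
invariant under the modular group, and then refine the partition so as to
exclude the off-diagonal part of that algebra. In type $III_1$ only a small
part of the functional survives this replacement, and each step moves the
state. The main point is that the gain is much larger than the square of this
movement, and that successive movements are orthogonal.

Several ingredients have familiar origins. The passage from completely positive
maps to subalgebras is in the spirit of Haagerup~\cite{Ha2}. The integration
over spectral projections comes from Namioka and Connes~\cite{Co2}, the gain
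from cutting a spectrum into short intervals comes from the Weyl--von Neumann
theorem, and the sparse random selection resembles the R\"odl nibble. Our test
for maximal injectivity is related to those of \cite{BC} and
N.~Ozawa~\cite{Oz}. Baire category was used for minimal nuclear extensions of
C$^*$-algebras by Y.~Suzuki~\cite{Su}.

There are six sections. Section 1 collects preliminaries. Sections 2 and 3
contain the two key lemmas: the replacement just described, and the existence
of two partitions which are far from lying in a common injective algebra.
Section 4 treats masas. The main result is proved in Section 5, and Section 6
contains some remarks. For modular theory and the structure of factors we refer
to~\cite{Ta}.

\section{Preliminaries}

We discuss standard forms, a family of seminorms on the predual, dilations, and
two facts about masas.

\subsection{Standard forms and partitions}

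Let $\M$ act standardly on $\H$. We write $\eta a=Ja^*J\eta$ and
$\eta^*=J\eta$. Matrices over $\M$ act on matrices over $\H$, which carry the
Hilbert space norm. The vector in the positive cone representing a normal
positive functional $\varphi$ is $\xi_\varphi$, and the centralizer of
$\varphi$ is $\M_\varphi$. We call a vector \emph{faithful} if it lies in the
cone and is cyclic, or equivalently separating. For $\xi$ in the cone put
\[
 \omega^\xi_x(a)=\la a,x\ra_\xi=\la a\xi,\xi x\ra\qquad(a,x\in\M).
\]
This is a positive sesquilinear form. If $\xi$ is faithful it is an inner
product, and the functionals $\omega^\xi_x$ are norm dense in $\M_*$.

Left and right multiplication commute. Hence, for $S=S^*$ and a $1$-Lipschitz
function $G$,
\begin{equation}\label{lip}
 \|G(S)\eta-\eta G(S)\|\le\|S\eta-\eta S\|.
\end{equation}
If faithful vectors $\xi_\nu$ converge to a faithful vector $\xi$, then their
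modular groups satisfy
\begin{equation}\label{mod}
 \sup_{|t|\le1}\|\omega\circ\sigma^{\xi_\nu}_t-\omega\circ\sigma^\xi_t\|\to0
 \qquad(\omega\in\M_*).
\end{equation}
Indeed, $\Delta_{\xi_\nu}^{1/2}a\xi_\nu=\xi_\nu a\to\Delta_\xi^{1/2}a\xi$ and
$\M\xi$ is a core, so the modular operators converge in the strong resolvent
sense.

A \emph{partition} is a finite-dimensional abelian subalgebra $\C$, and its
\emph{atoms} are its minimal projections. It is \emph{large} if all its atoms
are infinite in $\M$. Convergence of partitions means strong convergence of a
fixed number of labelled atoms. For an operator or a vector $a$, let
$\Pi_\C(a)=\sum_e eae$, summed over the atoms. On $\H$ this is the orthogonal
projection onto the vectors commuting with $\C$. If $\xi$ is faithful, so is
$\Pi_\C\xi$, because it is the average of $u\xi u^*$ over a finite group and so
dominates a multiple of $\xi$ in the cone. If partitions $\C_\nu$ increase and
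generate a masa $\A$, then Kaplansky's theorem and weak compactness give
\begin{equation}\label{pave}
 \lim_\nu\|\omega|_{\C_\nu}\|=\|\omega|_\A\|
 =\lim_\nu\|\omega\circ\Pi_{\C_\nu}\|\qquad(\omega\in\M_*).
\end{equation}

\subsection{A test for maximal injectivity}

Let $\C\subseteq\M$ be any finite-dimensional $*$-subalgebra. A
\emph{$\C$-column} is an element $k\in M_{n,1}(\M)$ together with a unital
$*$-representation $\pi:\C\to M_n(\mathbb C)$ such that $kc=\pi(c)k$ for all
$c\in\C$. For $\omega\in\M_*$ put
\[
 \beta(\omega;\C,\D)=\sup|\omega(k^*Yl)|,\qquad
 \beta(\omega;\C)=\beta(\omega;\C,\C),
\]
where $k$ is a $\C$-column, $l$ is a $\D$-column, $Y$ is a scalar matrix, and
all three are contractions. This is a seminorm in $\omega$, bounded by
$\|\omega\|$, and it decreases when $\C$ or $\D$ is enlarged. By stacking $k$
and $l$ we see that requiring $k=l$ in $\beta(\omega;\C)$ loses at most a
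factor $2$.

\begin{Lemma}\label{beta}
Let $\C,\D$ be partitions with atoms $(e_i)$ and $(f_j)$.
\begin{enumerate}
\item[(i)] Let $\beta_0(\omega;\C,\D)$ be the supremum of
$|\omega(\sum_{i,j}e_i\theta(Y_{ij})f_j)|$ over all $n$, all completely
positive contractions $\theta:M_n(\mathbb C)\to\M$, and all contractions
$[Y_{ij}]$ with entries in $M_n(\mathbb C)$. Then
$\beta_0\le\beta\le2\beta_0$.
\item[(ii)] If $\P$ is injective and $\C\subseteq\P\subseteq\M$, then
$\|\omega|_\P\|\le\beta(\omega;\C)$.
\item[(iii)] $\beta(\omega;\C,\D)$ depends continuously on $\C$ and $\D$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Factoring the Choi matrix of $\theta$ gives
$\theta(Y)=k_0^*(Y\otimes1)k_0$ with a contractive column $k_0$. The columns
$(k_0e_i)_i$ and $(k_0f_j)_j$ show that $\beta_0\le\beta$. Conversely,
$k^*Yl=\sum e_ik^*\pi(e_i)Y\pi'(f_j)lf_j$, and $[\pi(e_i)Y\pi'(f_j)]$ is a
contraction. Use $\theta(T)=\frac12m^*Tm$, where $m$ is $k$ stacked on $l$.

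(ii) An injective algebra is semidiscrete, so there are unital completely
positive maps $\alpha:\P\to M_n(\mathbb C)$ and $\theta:M_n(\mathbb C)\to\P$
with $\theta\alpha\to\mathrm{id}$ pointwise ultraweakly. For a contraction
$y\in\P$, take $Y_{ij}=\alpha(e_iye_j)$ in (i).

(iii) If $\tilde\C$ has atoms $(\tilde e_i)$, then $T=\sum e_i\tilde e_i$ is a
contraction, and $k\mapsto kT$ takes $\C$-columns to $\tilde\C$-columns. The
map $k\mapsto kT^*$ goes the other way. As $\tilde\C\to\C$, $T\to1$
$*$-strongly. If $T'$ is defined likewise for $\D$, both
$\omega(T^*\cdot T')$ and $\omega(T\cdot T'^*)$ tend to $\omega$ in norm.
\end{proof}

No conditional expectation onto $\P$ is required in (ii). By the Hahn--Banach
theorem we obtain the following test.

\begin{Corollary}\label{test}
Let $\BB\subseteq\M$ be injective. Suppose that
$\inf_\C\beta(\omega;\C)\le\|\omega|_\BB\|$ for all $\omega$ in a dense subset
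of $\M_*$, where $\C$ runs over the partitions in $\BB$. Then $\BB$ is maximal
injective in $\M$.
\end{Corollary}

\subsection{Dilations}

We give the set of normal unital completely positive maps $\Theta:\BB\to\M$
the topology of norm convergence of $\omega\circ\Theta$ for each
$\omega\in\M_*$. It is a Polish space. Let $\Emb(\BB,\M)$ be the subset of
faithful $*$-homomorphisms. This subset is a $G_\delta$, hence Polish. Indeed,
fix a faithful normal state $\psi$ on $\M$. Multiplicativity means that the
nonnegative upper semicontinuous functions
$\psi\Theta(b^*b)-\|\Theta(b)\xi_\psi\|^2$ vanish for $b$ in a countable
$*$-strongly dense subset of the unit ball. Faithfulness means that
$\xi_{\psi\Theta}$ is cyclic. On $\Emb(\BB,\M)$ the maps $\pi\mapsto\pi(b)$ are
strongly continuous.

\begin{Lemma}\label{dil}
Let $\M$ be an infinite factor.
\begin{enumerate}
\item[(i)] If $\C$ is a large partition, there are isometries
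$s_\nu\in\C'\cap\M$ tending $*$-strongly to $1$ such that $e(1-s_\nu s_\nu^*)$
is infinite for each atom $e$. Every partition containing $\C$ is a limit of
large partitions containing $\C$.
\item[(ii)] For any $\BB$, the set $\Emb(\BB,\M)$ is dense among the normal
unital completely positive maps.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Split off a tensor factor $\B(\ell^2)$ from each $e\M e$, and use
isometries of infinite corank fixing the first $\nu$ basis vectors. For the
second assertion, replace each atom $q\le e$ of the finer partition by the sum
of $s_\nu qs_\nu^*$ and an infinite piece of $e(1-s_\nu s_\nu^*)$.

(ii) Stinespring's construction and $\M\cong\M\otime\B(\ell^2)$ give
$\Theta=V^*\pi(\cdot)V$ with an isometry $V\in\M$ and a normal unital
$*$-homomorphism $\pi:\BB\to\M$. We can make $\pi$ faithful by adding a direct
summand. Each $Vs_\nu s_\nu^*$ extends to a unitary $u_\nu$, and $u_\nu\to V$
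strongly. So $u_\nu^*\pi(\cdot)u_\nu\to\Theta$.
\end{proof}

\subsection{Maximal abelian subalgebras}

We use two theorems of Popa. The first says that if $\N\subseteq\M$ is finite,
is the range of a faithful normal conditional expectation, and satisfies
$\N'\cap\M\subseteq\N$, then $\N$ contains a masa of $\M$~\cite{Po1}. The
second is the following \cite[Theorem 5.5]{Po4}.

\medskip
\noindent{\bf Popa's Flatness Theorem.} \emph{Let $\M$ be a factor which is not
of type $I$. Given finitely many normal states and $\eps>0$, there is a masa of
$\M$ on which any two of these states differ by less than $\eps$ in norm.}

\begin{Lemma}\label{good}
In a factor $\M$ of type $II_\infty$ or $III$, the faithful normal states whose
centralizer contains a masa of $\M$ are norm dense in the normal states.
\end{Lemma}

\begin{proof}
If $\M$ has type $III_1$, its bicentralizer is trivial \cite[Theorem C]{HM}
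(see also \cite{Zh}). So some faithful normal state satisfies
$\M_\varphi'\cap\M=\mathbb C$, by \cite[Theorem 3.1]{Ha3}. Popa's first theorem
applies to $\M_\varphi$, and the unitary orbit of $\varphi$ is dense by the
Connes--St\o rmer theorem~\cite{CS}.

For the other types, consider a semifinite $\N\subseteq\M$ with trace $\tau$,
with a faithful normal expectation ${\bf E}$, and with
$\N'\cap\M\subseteq\N$. Every normal state factoring through ${\bf E}$ is a
limit of states
\begin{equation}\label{step}
 \varphi=\sum_nc_n\,\tau(p_n{\bf E}(\cdot)),\qquad c_n>0,
\end{equation}
where the $p_n\in\N$ are projections of finite trace with sum $1$. The algebra
$\bigoplus p_n\N p_n\subseteq\M_\varphi$ contains a masa of $\M$, by Popa's
first theorem. In type $II_\infty$ take $\N=\M$. In type $III_\lambda$,
$0<\lambda<1$, each faithful normal state is $\psi(h\,\cdot)$, where
$h\in\M_\psi$ and $\sigma^\psi$ has period $2\pi/|\log\lambda|$. Take
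$\N=\M_\psi$ \cite[Section 4]{Co1}. In type $III_0$ there is an increasing
sequence of such algebras $\N$, beginning with the discrete core, whose
expectations converge to the identity pointwise in norm on $\M_*$
\cite[Section 5]{Co1}, \cite[Section 8]{HS}.
\end{proof}

\section{Finite-dimensional models}

In this section $\varphi$ is a faithful normal state on $\M$, and
$\A\subseteq\M_\varphi$ is a masa of $\M$. We are also given a faithful vector
$\xi$ with $\|\xi\|\le1$, unrelated to $\varphi$, and a finite-dimensional
$*$-subalgebra $\C$ commuting with $\xi$.

A \emph{model} over $\C$ consists of finitely many blocks and a column. The
block $j$ has a nonzero projection $z_j\in\A$, a unital $*$-representation
$\pi_j:\C\to M_{n_j}(\mathbb C)$, a positive matrix $h_j$ commuting with
$\pi_j(\C)$, and a contraction $Z_j\in M_{n_j}(\mathbb C)$. Put
\[
 p=\bigoplus_j1_{n_j}\otimes z_j,\quad
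 \zeta=\bigoplus_jh_j\otimes z_j\xi_\varphi,\quad
 Z=\bigoplus_jZ_j,\quad \pi=\bigoplus_j\pi_j .
\]
The column is a contraction $v=pv$ with $vc=\pi(c)v$ for $c\in\C$. The
\emph{functional} and the \emph{defect} of the model are
\[
 \kappa(a)=\la av^*\zeta,v^*\zeta Z\ra,\qquad
 d=\|v\xi-\zeta v\|^2+\|\zeta\|\,\|\zeta(p-vv^*)^{1/2}\| .
\]
In the ideal case $vv^*=p$, $v\xi=\zeta v$, the finite-dimensional algebra
$v^*(\bigoplus M_{n_j}(\mathbb C))v$ is invariant under $\sigma^\xi$, and
$\kappa=\omega^\xi_{v^*Zv}$.

We come to the first key lemma. Its constants $b$ and $f$ do not depend on
$\M$, $\xi$ or $\C$. The symbol $\Ex$ denotes the mean on a finite probability
space.

\begin{Lemma}\label{round}
For $c,t_0>0$ there is $b\in(0,1]$, and for each $\eps>0$ there is then
$f\in(0,1)$, with the following property. Let $x\in\M$ be a contraction such
that $\omega=\omega^\xi_x$ satisfies
\[
 \beta(\omega;\C)>c,\qquad
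 \|\omega\circ\sigma^\xi_t-\omega\|\le c/8\quad(|t|\le t_0).
\]
Let $\xi_0$ be a vector in the cone with $\|\xi_0\|\le1$. Then there are a
random model over $\C$ and a random $y\in\M$ such that
\begin{enumerate}
\item[(i)] $\Ex y=f\hat y$, where $\mathrm{Re}\,\omega(\hat y)\ge b$ and
$|\rho(\hat y)|\le\beta(\rho;\C)$ for all $\rho\in\M_*$;
\item[(ii)] $\Ex\la y,y\ra_{\xi_0}\le3f$;
\item[(iii)] $\Ex d\le\eps f$ and
$\Ex\|\kappa-\omega^{\xi_0}_y\|\le(\eps+2\|\xi-\xi_0\|)f$.
\end{enumerate}
If $\varphi$ is a trace and $\xi=\xi_\varphi$, we may take all $h_j=1$.
\end{Lemma}

\begin{proof}
The proof has parameters $\gamma,\delta,f\in(0,1)$, chosen in this order at the
end.

\emph{Step 1. Cutting the spectrum.} Let $\Delta$ be the relative modular
operator with $\Delta^{1/2}a\xi=\xi_\varphi a$, and let $L=\log\Delta$. It
commutes with the left action of $\A$ and the right action of $\C$. The
complete isometries $\alpha_t(a)=\Delta^{it}a\Delta_\xi^{-it}$ of $\M$ preserve
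$\C$-columns and satisfy
\[
 \alpha_t(a)\xi=e^{itL}a\xi,\qquad
 \alpha_t(a)^*\alpha_t(a')=\sigma^\xi_t(a^*a').
\]
For $g(s)=\int\check g(t)e^{its}dt$ with $\check g$ integrable, put
$g*a=\int\check g(t)\alpha_t(a)\,dt$. Then $(g*a)\xi=g(L)a\xi$. We shall often
use that
\begin{equation}\label{form}
 \omega(a'^*a)=\la a\xi x^*,a'\xi\ra .
\end{equation}

Choose a contractive $\C$-column $k$, of length $n$, and a contraction $Y$ with
$\mathrm{Re}\,\omega(k^*Yk)>c/2$. After averaging with a Fej\'er kernel we may
assume that $k\xi$ has compact spectral support for $L$.

Let $g\in C_c^\infty(0,1)$. For a mesh $r>0$ and an offset $o$, put
$g_m(s)=g((s-o)/r-m)$, $m\in\mathbb Z$. There is a constant $K_g\ge1$,
depending only on $g$, such that every column $l$ for which $l\xi$ has compact
spectral support satisfies
\begin{equation}\label{grid}
 \Big\|\sum_mg_m*l\Big\|\le K_g\|l\|,\qquad
 \sum_m(g_m*l)^*(g_m*l)\le K_g^2\|l\|^2 .
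\end{equation}
Indeed, for $0\le\vartheta\le2\pi$ the function $\sum_me^{im\vartheta}g(s-m)$
is $e^{i\vartheta s}$ times a smooth periodic function whose Fourier
coefficients have $\ell^1$ norm bounded uniformly in $\vartheta$. So
$\|\sum e^{im\vartheta}g_m*l\|\le K_g\|l\|$. Take $\vartheta=0$ for the first
inequality, and average the absolute square over $\vartheta$ for the second.

First fix $g\ge0$ with $\int g^2=1$, and use a large mesh $R\ge2$. By
\eqref{form} and Plancherel's theorem, the mean over $o\in[0,R]$ of
$\sum_i\omega((g_i*k)^*Y(g_i*k))$ is
\[
 \int\omega\big(\sigma^\xi_{t/R}(k^*Yk)\big)\,2\pi|\check g(t)|^2dt .
\]
The measure here has mass one. So the real part exceeds $c/4$ for a suitable
$R=R(c,t_0)$. Fix an offset for which the real part of the sum exceeds $c/4$.

Next take $g'\in C_c^\infty(0,1)$ with $0\le g'\le1$ and
$2K_g^2\|1-g'\|_{L^2(0,1)}\le c/8$. Use it with mesh $\delta$ on the stacked
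column $l=(g_i*k)_i$. For some offset,
$\|(l-\sum_mg'_m*l)\xi\|\le K_g\|1-g'\|_{L^2(0,1)}$. By \eqref{form}, replacing
$l$ by $\sum_mg_m'*l$ changes the preceding sum by at most $c/8$. Put
\[
 k_{i,m}=(K_gK_{g'})^{-1}g'_m*(g_i*k),\qquad k_i=\sum_mk_{i,m},
\]
and discard the zero terms. We have finitely many $\C$-columns with
\begin{equation}\label{cols}
 \sum_ik_i^*k_i\le1,\qquad\sum_{i,m}k_{i,m}^*k_{i,m}\le1,\qquad
 \mathrm{Re}\sum_i\omega(k_i^*Yk_i)\ge c_1,
\end{equation}
where $c_1\in(0,1]$ depends only on $c$. The spectral support of $k_{i,m}\xi$
lies in $[s_i,s_i+R]\cap I_m$, where the $I_m$ are disjoint intervals of length
$\delta$. For each $i$ there are at most $\ell=2R/\delta$ values of $m$.

\emph{Step 2. Local blocks.} Let $\Z\subseteq\A$ be a partition. The blocks
will be indexed by pairs $j=(i,z)$, where $z$ is an atom of $\Z$, and $z_j=z$.
Give $z\M$ the inner product
\[
 (a|a')=\varphi(aa'^*)/\varphi(z)
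 =\la\xi_\varphi a,\xi_\varphi a'\ra/\varphi(z).
\]
Let $\K_{j,m}$ be the span of the entries of $zk_{i,m}$. For different $m$
these spaces are orthogonal, and each is invariant under right multiplication
by $\C$. Let $\K_j$ be their sum and $\mu_j=\varphi(z)e^{-s_i}$. Since
$a\xi=e^{-L/2}\xi_\varphi a$,
\begin{equation}\label{norms}
 e^{-R}\mu_j(a|a)\le\|a\xi\|^2\le\mu_j(a|a)\qquad(a\in\K_j).
\end{equation}
There is a positive linear map $\Gamma:\B(\K_j)\to\M$ taking the rank one
operator $(\cdot|a')a$ to $a'^*a$. Define $X_j\in\B(\K_j)$ by
$(X_ja|a')=\omega(a'^*a)$. Then $\omega(\Gamma(T))=\Tr(X_jT)$, and
$\|X_j\|\le\mu_j$ by \eqref{form} and \eqref{norms}.

Let $S_j=\sum_a(\cdot|a)a$, summed over the entries $a$ of $zk_i$. Let
$\bar S_j$ be the same sum over the entries of all the $zk_{i,m}$. Both
operators commute with the right action of $\C$, and $\bar S_j$ preserves each
$\K_{j,m}$. By the Cauchy--Schwarz inequality $S_j\le\ell\bar S_j$. Also
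$S_j\le1$, because the Gram matrix of the entries of $zk_i$ is a contraction.
From \eqref{cols} and \eqref{norms},
\begin{equation}\label{sums}
 \sum_j\Gamma(S_j)\le1,\qquad\sum_j\Gamma(\bar S_j)\le1,\qquad
 \sum_j\mu_j\Tr S_j\le e^R .
\end{equation}
Put $\Lambda=\ell/\gamma$, and for $0<\theta<1$ let
\[
 P_{j,\theta}=1_{(\theta,\infty)}(S_j),\qquad
 \bar P_{j,\theta}=1_{(\theta/\Lambda,\infty)}(\bar S_j).
\]
Since $P_{j,\theta}\le\ell\bar S_j/\theta$, we have
\begin{equation}\label{near}
 \|(1-\bar P_{j,\theta})P_{j,\theta}\|^2\le\gamma .
\end{equation}

We can write $k_i^*zYk_i=\Gamma(S_j^{1/2}US_j^{1/2})$ with a contraction $U$.
In an eigenbasis of $S_j$, with eigenvalues $\lambda_r$,
\begin{align*}
 |\omega(k_i^*zYk_i)|^2
 &\le\Big(\sum_{r,s}|U_{rs}|^2\max(\lambda_r,\lambda_s)\Big)
     \Big(\sum_{r,s}|(X_j)_{sr}|^2\min(\lambda_r,\lambda_s)\Big)\\
 &\le2\Tr S_j\int_0^1\|P_{j,\theta}X_jP_{j,\theta}\|_2^2\,d\theta\\
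 &\le2\mu_j\Tr S_j\int_0^1\|P_{j,\theta}X_jP_{j,\theta}\|_1\,d\theta .
\end{align*}
Put $b=c_1^2e^{-R}/4$. By \eqref{cols}, \eqref{sums} and the Cauchy--Schwarz
inequality, the sum over $j$ of the last integrals is at least $2b$. The sum of
the integrands is at most $n\sum_ie^{-s_i}$. So there is $\theta_0>0$,
independent of $\Z$, with
\begin{equation}\label{gain}
 \sum_j\int_{\theta_0}^1\|P_{j,\theta}X_jP_{j,\theta}\|_1\,d\theta\ge b .
\end{equation}

Let $w_{j,\theta}$ and $u_{j,\theta}$ be columns listing orthonormal bases of
the ranges of $P_{j,\theta}$ and $\bar P_{j,\theta}$. Choose the second basis
inside $\bigcup_m\K_{j,m}$. These are $\C$-columns, with
$w_{j,\theta}^*w_{j,\theta}=\Gamma(P_{j,\theta})$ and
$u_{j,\theta}^*u_{j,\theta}=\Gamma(\bar P_{j,\theta})$. Choose scalar
contractions $Y_{j,\theta}$ with
\[
 \omega(w_{j,\theta}^*Y_{j,\theta}w_{j,\theta})
 =\|P_{j,\theta}X_jP_{j,\theta}\|_1 .
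\]
All these choices can be made as step functions of $\theta$.

\emph{Step 3. Random selection.} Choose independent numbers $\theta_j$,
uniformly distributed on $[0,1/f]$. Keep the block $j$ only if
$\theta_0<\theta_j<1$, and write $w_j,u_j,Y_j$ for its data at $\theta_j$.
There are finitely many outcomes. Let $w$ and $u$ be the stacked columns, and
put $Y'=\bigoplus Y_j$ and $y=w^*Y'w$. By \eqref{sums},
\begin{equation}\label{mean}
 \Ex w^*w\le f,\qquad\Ex u^*u\le\Lambda f .
\end{equation}
Stacking the outcomes of $w$ with weights $(\text{probability}/f)^{1/2}$ gives
a contractive $\C$-column. Together with \eqref{gain}, this proves (i).

Let $\pi_j$ be the representation belonging to $u_j$. For each $m$ which
occurs, choose $t_m\in I_m$ in the spectrum of $L$. Let $h_j$ be diagonal, with
value $e^{-t_m/2}$ at the basis vectors in $\K_{j,m}$. It commutes with
$\pi_j(\C)$, and it is $1$ in the tracial case. This defines
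$p=\bigoplus p_j$ and $\zeta=\bigoplus\zeta_j$. Since
$|e^{(s-t_m)/2}-1|\le\delta$ on $I_m$,
\begin{equation}\label{eig}
 \|u\xi-\zeta u\|\le\delta\|u\xi\|,\qquad
 \|\zeta\|=\|\zeta u\|\le2\|u\xi\| .
\end{equation}

Let $\Z$ run through an increasing sequence generating $\A$, with everything
else fixed. The terms $o(1)$ below refer to this limit. For $a\in\M$ put
$r_z(a)=zaz-\varphi(za)\varphi(z)^{-1}z$. Then $\sum_zr_z(a)\to0$ strongly,
since both parts of the sum converge to the expectation of $a$ onto the masa
$\A$. So for fixed $\eta,\eta'\in\H$,
\[
 \sum_z\|r_z(a)\eta\|^2\to0,\qquad\sum_z|\la r_z(a)\eta,\eta'\ra|\to0 .
\]
Each of $w_j,u_j$ has the form $Az\bar k_i$, where $\bar k_i=(k_{i,m})_m$ and
$A$ is a scalar matrix. The size and norm of $A$ are bounded independently of
$\Z$, because $\theta_j>\theta_0$. By orthonormality, $w_jw_j^*-1\otimes z$ and
$u_ju_j^*-p_j$ have the form $A\,r_z(\bar k_i\bar k_i^*)A^*$, with $r_z$
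applied entrywise. Writing $y_j=w_j^*Y_jw_j$, we obtain, uniformly in the
outcome,
\begin{equation}\label{diag}
 \sum_j\|\zeta_j(u_ju_j^*-p_j)\|^2=o(1),\qquad
 \sum_j\|y_j\xi_0\|^2\le\|w\xi_0\|^2+o(1).
\end{equation}
The second estimate also holds for $y_j^*$. The $y_j$ are independent, so
\[
 \Ex\la y,y\ra_{\xi_0}
 \le\la\Ex y,\Ex y\ra_{\xi_0}+\sum_j\Ex\la y_j,y_j\ra_{\xi_0}
 \le f^2+f+o(1).
\]
Independence, \eqref{mean} and \eqref{eig} also give
\[
 \sum_{j\ne j'}\Ex\|\zeta_ju_ju_{j'}^*\|^2
 \le\Lambda f\,\Ex\|\zeta u\|^2\le4\Lambda^2f^2 .
\]
In view of \eqref{diag}, we can now fix $\Z$ so that (ii) holds and
\begin{equation}\label{second}
 \Ex\|\zeta(uu^*-p)\|^2\le5\Lambda^2f^2 .
\end{equation}

\emph{Step 4. The model.} Let $v=F(uu^*)u$, where $F(t)=\min(1,t^{-1/2})$. It
is a contractive $\C$-column for $\pi$. Apply \eqref{lip} to
$S=\left(\begin{smallmatrix}0&u\\u^*&0\end{smallmatrix}\right)$,
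$\eta=\zeta\oplus\xi$ and $G(t)=tF(t^2)$. This gives
$\|v\xi-\zeta v\|\le\|u\xi-\zeta u\|$. Functional calculus gives
\[
 \|\zeta(u-v)\|\le\|\zeta(uu^*-p)\|,\qquad
 \|\zeta(p-vv^*)^{1/2}\|^2\le\|\zeta\|\,\|\zeta(uu^*-p)\| .
\]
By \eqref{mean}, \eqref{eig}, \eqref{second} and H\"older's inequality,
\begin{equation}\label{defect}
 \Ex d\le\delta^2\Lambda f+5(\Lambda f)^{5/4}.
\end{equation}

Let $Q_j$ be the scalar contraction such that $Q_ju_j$ is obtained by applying
$\bar P_{j,\theta_j}$ to each entry of $w_j$. Put $Q=\bigoplus Q_j$ and
$Z=Q^*Y'Q$. This completes the model. By \eqref{norms} and \eqref{near},
$\|(w-Qu)\xi\|^2\le\gamma e^R\|w\xi\|^2$. Hence
\begin{equation}\label{error}
 \Ex\|w\xi-Q\zeta v\|^2\le3f(\gamma e^R+\delta^2\Lambda+5\Lambda^2f).
\end{equation}
Both $\kappa$ and $\omega^{\xi_0}_y$ have the form
$a\mapsto\la a\eta^*,\eta^*Y'\ra$, with $\eta=Q\zeta v$ and $\eta=w\xi_0$
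respectively. Two functionals of this form differ by at most
$\|\eta-\eta'\|(\|\eta\|+\|\eta'\|)$. Compare each with $\eta'=w\xi$. If the
right side of \eqref{error} is $\eps_1^2f$, we get
\[
 \Ex\|\kappa-\omega_y^{\xi_0}\|
 \le(2\eps_1+\eps_1^2+2\|\xi-\xi_0\|)f .
\]
Finally, $\delta^2\Lambda=2R\delta/\gamma$. So \eqref{defect} and \eqref{error}
give (iii) if $\gamma$, then $\delta$, and then $f$ are chosen small enough in
terms of $R$ and $\eps$.
\end{proof}

\section{Two incompatible partitions}

If partitions $\E,\F$ lie in one injective subalgebra, the proof of
Lemma~\ref{beta}(ii) shows that $\beta(\varphi;\E,\F)=1$ for every normal state
$\varphi$. We now use non-injectivity to make this number small. We begin with
finite algebras.

Let $(\Q,\tau)$ be a $II_1$ factor, and write $\beta(x;\C)$ for
$\beta(\tau(x^*\cdot);\C)$.

\begin{Lemma}\label{greedy}
If $\Q$ is not injective and $\eps>0$, there are a unitary $x\in\Q$ and a
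subalgebra $\D\cong M_r(\mathbb C)$, with $r$ an arbitrarily large prime, such
that $\beta(x;\D)\le\eps$.
\end{Lemma}

\begin{proof}
By Connes' theorem \cite{Co2}, \cite[Lemma 2.2]{Ha1}, there are unitaries
$x_1,\dots,x_m$ with $\|\frac1m\sum x_i\otimes\bar x_i\|_{\min}<1$. Taking a
power, we may assume that this norm is at most $\eps^2/4$. Let $\D$ be a full
matrix subalgebra. Testing this operator on the Jones projection of $\D$,
viewed as a Hilbert--Schmidt operator on $L^2(\Q)$, gives
$\frac1m\sum\|{\bf E}_\D x_i\|_2^2\le\eps^2/4$.

Take $b$ from Lemma~\ref{round} for $c=\eps/4$ and $t_0=1$, and take $f$ for
the tolerance $b/10$. Consider the supremum of $\sum_i\|{\bf E}_\D x_i\|_2^2$
over all finite-dimensional $\D$. The unit ball of a finite-dimensional
subalgebra can be approximated in $2$-norm from a full matrix subalgebra of any
sufficiently large order. So there is $\D\cong M_r(\mathbb C)$, with $r$ a
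large prime, which misses the supremum by less than $b^2f^2$. It suffices to
prove that $x=\frac12(x_i-{\bf E}_\D x_i)$ satisfies $\beta(x;\D)\le\eps/4$ for
every $i$, since then some $i$ has $\beta(x_i;\D)\le\eps$.

Suppose not. Apply Lemma~\ref{round} with $\varphi=\tau$, $\xi=\xi_0=\xi_\tau$
and any masa. Some outcome is a model over $\D$ with
$\mathrm{Re}\,\kappa(x)-4d\ge bf/2$. Let $\Tr$ denote the unnormalized trace on
matrices over $\Q$, and let $t=\Tr(p-vv^*)$. As $h_j=1$, we have
$\kappa(x)=\tau((v^*Zv)^*x)$ and $d=\|p\|_2\sqrt t$.

Since $\Tr vv^*\le1$, there are projections $z_j'\le z_j$ such that
$p'=\bigoplus1\otimes z_j'$ has $\Tr p'\le1$ and $\Tr(p-p')\le t$. The polar
part of $p'v$ intertwines $\D$ with $\pi(\D)$. By comparison of projections it
extends to an intertwining partial isometry $\hat v$ with
$\hat v\hat v^*=p'$. Then $\|\hat v-v\|_2\le2\sqrt t$, so
$\|\hat v^*Z\hat v-v^*Zv\|_1\le4d$. The finite-dimensional algebra
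\[
 \D_1=\hat v^*\Big(\bigoplus_jM_{n_j}(\mathbb C)\otimes z_j'\Big)\hat v
      +\D(1-\hat v^*\hat v)
\]
contains $\D$ and the contraction $\hat v^*Z\hat v$. Thus
$\|{\bf E}_{\D_1}x\|_2\ge bf/2$, and
$\|{\bf E}_{\D_1}x_i\|_2^2\ge\|{\bf E}_\D x_i\|_2^2+b^2f^2$. This contradicts
the choice of $\D$.
\end{proof}

\begin{Lemma}\label{finite}
Let $\N$ be a finite von Neumann algebra with no injective direct summand, and
let $\tau$ be a faithful normal tracial state. Then
$\inf\beta(\tau;\E,\F)=0$, where $\E,\F$ run over the partitions in $\N$.
\end{Lemma}

\begin{proof}
We first describe $\beta$ in a $II_1$ factor $\Q$. Call a positive finite rank
operator $\eta$ on a finite multiple of $L^2(\Q)$ \emph{admissible for $\C$} if
it commutes with the left action of $\C$ and $\|a\eta\|_{HS}\le\|a\|_2$ for all
$a\in\Q$. Put $q_\eta(x)=\Tr(\eta x\eta x^*)$. For a unitary $x$, H\"older's
inequality gives $\|\eta x\eta\|_1^2\le q_\eta(x)\le\|\eta x\eta\|_1$.

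A contractive $\C$-column $k$ defines $T:L^2(\Q)\to\mathbb C^n$ by
$Ta=(\tau(k_ia))_i$. Then $\eta=|T|$ is admissible, and
$\tau(x^*k^*Yk)=\Tr(YTx^*T^*)$. The supremum of the modulus over contractions
$Y$ is $\|\eta x\eta\|_1$. Conversely, let $\eta$ be admissible, and let
$(\epsilon_i)$ be an orthonormal basis of its range. Denote the components of
$\eta\epsilon_i$ by $k_{i,s}^*\in L^2(\Q)$. Admissibility says that $(k_{i,s})$
is a contractive $\C$-column, and the same computation with $Y\otimes1$ gives
$\|\eta x\eta\|_1\le\beta(x;\C)$. Therefore
\begin{equation}\label{q}
 \tfrac14\beta(x;\C)^2\le\sup_\eta q_\eta(x)\le\beta(x;\C).
\end{equation}

Now let $\N$ be a factor, and write $\N=M_K(\mathbb C)\otimes\Q$. Take $x$ and
$\D\cong M_r(\mathbb C)$ in $\Q$ from Lemma~\ref{greedy}, with $r\ge K$. Let
$U,V$ be the clock and shift matrices of $\D$, and let $\C_a$ be the partition
generated by $UV^a$, $1\le a\le K$. Conjugation by $U$ and $V$ defines an
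action of $(\mathbb Z/r)^2$ on Hilbert--Schmidt operators. The projection
$\Pi_a$ onto the operators commuting with $\C_a$ is the average over a line in
$(\mathbb Z/r)^2$. As $r$ is prime, $\Pi_a\Pi_{a'}=\Pi$ for $a\ne a'$, where
$\Pi$ projects onto the operators commuting with $\D$.

Put $\E=\bigoplus_ae_{aa}\otimes\C_a$ and $W=\Phi\otimes x$, where $\Phi$ is
the unitary Fourier matrix of order $K$. Let $\eta$ be admissible for $\E$.
Then $\eta=\bigoplus\eta_a$, where each $K^{1/2}\eta_a$ is admissible for
$\C_a$. With $\bar\eta=K^{-1/2}\sum\eta_a$ we have $q_\eta(W)=q_{\bar\eta}(x)$.
The operator $\Pi\bar\eta$ is admissible for $\D$. The vectors
$\eta_a-\Pi\eta_a$ are orthogonal, so
$\|\bar\eta-\Pi\bar\eta\|_{HS}^2\le1/K$. Hence
$q_\eta(W)\le\eps+2K^{-1/2}$. The map $l\mapsto lW^*$ is a bijection from
$\E$-columns to $W\E W^*$-columns. So by \eqref{q},
\[
 \beta(\tau;\E,W\E W^*)=\beta(W;\E)\le2(\eps+2K^{-1/2})^{1/2},
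\]
which is as small as we wish.

In general, almost all factors in the central decomposition of $\N$ are
non-injective~\cite{Co2}. There is a countable family of measurable fields of
partitions which is dense in almost every fibre. For two such fields, the
fibrewise value of $\beta_0$ is a supremum of countably many measurable
functions. By the factor case and Lemma~\ref{beta}, we may therefore choose
measurable fields with fibrewise value of $\beta$ less than $\eps$. After
making them trivial on a set of measure less than $\eps$, the number of atoms
is bounded, and they define partitions $\E,\F$ in $\N$. Disintegrating the
columns gives $\beta(\tau;\E,\F)\le2\eps$.
\end{proof}

Here is the second key lemma.

\begin{Lemma}\label{pair}
Let $\M$ be a non-injective infinite factor. There are a faithful normal state
$\varphi$ and a masa $\A\subseteq\M_\varphi$ of $\M$ with the following
property. For every nonzero projection $z\in\A$ and every $\eps>0$, there are
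partitions $\E,\F$ in $z\M z$ with
\[
 \|z\xi_\varphi-\Pi_\E(z\xi_\varphi)\|<\eps,\quad
 \|z\xi_\varphi-\Pi_\F(z\xi_\varphi)\|<\eps,\quad
 \beta(\varphi|_{z\M z};\E,\F)<\eps .
\]
\end{Lemma}

\begin{proof}
Suppose that $\M$ is not of type $III_1$. Then $\M=\N$ is semifinite, or $\M$
has a discrete decomposition $\N\rtimes\mathbb Z$. In the second case the
largest injective central summand of $\N$ is invariant, hence is $0$ or $\N$.
It is not $\N$, since a crossed product of an injective algebra by an abelian
group is injective. So in both cases $\N$ has no injective summand. Take
$\varphi$ as in \eqref{step}, and take a masa $\A$ of $\M$ inside
$\Q=\bigoplus p_n\N p_n$. Apply Lemma~\ref{finite} to $z\Q z$. The resulting
partitions commute with $\xi_\varphi$. Composing with the $\varphi$-preserving
expectation shows that $\beta_0$ has the same value in $z\M z$ as in $z\Q z$.

Let $\M$ be of type $III_1$, and take any $\varphi$ and $\A$ from
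Lemma~\ref{good}. We have $z\M z\cong\M$, and any two normal states of $\M$ are
approximately unitarily conjugate~\cite{CS}. So it suffices to find partitions
satisfying the three inequalities for $z=1$ and for \emph{some} normal state,
which may depend on $\eps$.

Write $\M=\N\rtimes\mathbb R\subseteq\N\otime\B(L^2(\mathbb R))$, where $\N$ is
a $II_\infty$ factor, necessarily non-injective. Let $p\in\N$ be a projection
of trace one, and let $\tau_p=\tau(p\cdot p)$. Apply Lemma~\ref{finite} to
$p\N p$ and add the atom $1-p$. We get partitions $\E,\F$ in the centralizer of
$\tau_p$ with $\beta_0(\tau_p;\E,\F)<\eps/2$, computed in $\N$.

Let $f_\nu\in L^2(\mathbb R)$ be unit vectors whose supports shrink to $0$. Put
$V_\nu\eta=\eta\otimes f_\nu$ for $\eta\in L^2(\N)$. The maps
${\bf E}_\nu=V_\nu^*\cdot V_\nu$ from $\M$ to $\N$ are normal, unital and
completely positive. By continuity of the action,
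$\|aV_\nu\eta-V_\nu a\eta\|\to0$ for $a\in\N\subseteq\M$. So the states
$\varphi_\nu=\tau_p\circ{\bf E}_\nu$ satisfy
\[
 \sup_{\|y\|\le1}|\varphi_\nu(aya')-\tau_p(a{\bf E}_\nu(y)a')|\to0
 \qquad(a,a'\in\N).
\]
It follows that $\beta_0(\varphi_\nu;\E,\F)<\eps/2$ for large $\nu$, and that
$\|e\varphi_\nu-\varphi_\nu e\|\to0$ for all atoms $e$ of $\E$ and $\F$. The
Araki--Powers--St\o rmer inequality, applied to conjugation by $1-2e$, gives
$\|e\xi_{\varphi_\nu}-\xi_{\varphi_\nu}e\|\to0$.
\end{proof}

\section{The case of abelian subalgebras}

In Lemmas~\ref{refine} and \ref{kill} and Corollary~\ref{flat}, $\M$ is a
non-injective infinite factor. Models are taken with respect to the pair
$(\varphi,\A)$ of Lemma~\ref{pair}. For a projection $e$ and $\rho\in\M_*$ we
write $\rho^e(a)=\rho(ea(1-e))$.

\begin{Lemma}\label{refine}
Let $\C$ be a large partition commuting with $\xi$, and let $e\in\C$ be a
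projection. For every model over $\C$ and every $\eps>0$ there is a large
partition $\C_1\supseteq\C$ with
\[
 \|\xi-\Pi_{\C_1}\xi\|^2<8d+\eps,\qquad\beta(\kappa^e;\C_1)<2d+\eps .
\]
\end{Lemma}

\begin{proof}
Choose bases in which all $\pi_j(\C)$ and $h_j$ are diagonal. Each row $\alpha$
then has a projection $z_\alpha$, a number $h_\alpha$ and an atom $e_\alpha$ of
$\C$, with $v_\alpha=z_\alpha v_\alpha e_\alpha$. Let $s=s_\nu$ be as in
Lemma~\ref{dil}(i). Choose isometries $t_\alpha$ with mutually orthogonal
ranges and $t_\alpha t_\alpha^*\le e_\alpha(1-ss^*)$. Let $T$ be the column
$(t_\alpha^*)_\alpha$, and put
\[
 \hat v=vs^*+(p-vv^*)^{1/2}T .
\]
This is a $\C$-column with $\hat v\hat v^*=p$. Its entries $\hat v_\alpha$ are
partial isometries with final projections $z_\alpha$ and mutually orthogonal
initial projections under $e_\alpha$. As $\nu\to\infty$ we have
$\hat v\xi\to v\xi$ and $\|\zeta\hat v-\zeta v\|\to\|\zeta(p-vv^*)^{1/2}\|$.
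Let $\hat\kappa$ be the functional defined with $\hat v$ in place of $v$. For
large $\nu$,
\[
 \|\hat v\xi-\zeta\hat v\|^2<2d+\eps/4,\qquad\|\hat\kappa-\kappa\|<2d+\eps .
\]
Put $P=\hat v^*\hat v$ and $\xi'=(1-P)\xi(1-P)+\hat v^*\zeta\hat v$. Then
\[
 \xi-\xi'=(P\xi-\hat v^*\zeta\hat v)+(1-P)(\xi P-\hat v^*\zeta\hat v),
\]
so $\|\xi-\xi'\|^2\le4\|\hat v\xi-\zeta\hat v\|^2<8d+\eps$.

For each block $j$ take partitions $\E_j,\F_j$ in $z_j\M z_j$ from
Lemma~\ref{pair}, with a tolerance $\eps'$. For a row $\alpha$ of that block,
form the projections $\hat v_\alpha^*q\hat v_\alpha$, where $q$ runs over the
atoms of $\E_j$ if $e_\alpha\le e$, and over the atoms of $\F_j$ otherwise.
Together with $\C(1-P)$ these generate a partition $\C_1\supseteq\C$. Since
$\hat v^*\zeta\hat v=\sum h_\alpha\hat v_\alpha^*\xi_\varphi\hat v_\alpha$, we
have $\|\xi'-\Pi_{\C_1}\xi'\|\to0$ as $\eps'\to0$. Moreover,
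\[
 \hat\kappa^e(a)=\sum h_\alpha h_{\alpha'}\overline{Z_{\alpha\alpha'}}\,
 \varphi(\hat v_\alpha a\hat v_{\alpha'}^*),
\]
where $\alpha,\alpha'$ lie in a common block $j$, $e_\alpha\le e$ and
$e_{\alpha'}\le1-e$. If $\theta$ is a completely positive contraction into
$\M$, then $\frac12\hat v_\alpha\theta(\cdot)\hat v_{\alpha'}^*$ is the
restriction to an off-diagonal corner of a completely positive contraction into
$z_j\M z_j$. So Lemma~\ref{beta}(i) gives
\[
 \beta\big(\varphi(\hat v_\alpha\cdot\hat v_{\alpha'}^*);\C_1\big)
 \le4\beta(\varphi|_{z_j\M z_j};\E_j,\F_j)<4\eps' .
\]
Both required inequalities hold for small $\eps'$. They persist when $\C_1$ is
made large by Lemma~\ref{dil}(i), because of Lemma~\ref{beta}(iii).
\end{proof}

\begin{Lemma}\label{kill}
Let $\C_0$ be a large partition commuting with a faithful vector $\xi_0$,
$\|\xi_0\|\le1$. For every finite set $\Omega\subseteq\M_*$ and every
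$\eps_0>0$ there is a large partition $\C\supseteq\C_0$ with
\[
 \|\xi_0-\Pi_\C\xi_0\|<\eps_0,\qquad
 \beta(\omega-\omega\circ\Pi_{\C_0};\C)<\eps_0\quad(\omega\in\Omega).
\]
\end{Lemma}

\begin{proof}
We have $\omega-\omega\circ\Pi_{\C_0}=\sum_e\omega^e$, summed over the atoms.
These terms may be treated one after another, each time replacing
$(\C_0,\xi_0)$ by $(\C,\Pi_\C\xi_0)$. So it suffices to make $\beta(\omega;\C)$
small for a single $\omega=\omega^e$, with $e$ a projection in $\C_0$. Write
$\omega_x=\omega_x^{\xi_0}$, and note that $(\omega_x)^e=\omega_{ex(1-e)}$. By
density and scaling we may assume $\omega=\omega_x$, where $x\in e\M(1-e)$ is a
contraction.

If the assertion fails, there is $c>0$ such that $\beta(\omega_x;\C)\ge2c$ for
every large $\C\supseteq\C_0$ with $\|\xi_0-\Pi_\C\xi_0\|<c$. For such $\C$ put
$\xi=\Pi_\C\xi_0$. We have $\|\omega^\xi_x-\omega_x\|\le2\|\xi-\xi_0\|$. So by
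\eqref{mod} there are $t_0>0$ and $r\in(0,c)$ such that $\omega_x^\xi$
satisfies both hypotheses of Lemma~\ref{round} whenever $\|\xi-\xi_0\|\le r$.
Let $b$ be given by that lemma. Put $A=8/b$, decrease $r$ so that
$r\le b^2/(200A)$, and put $B=2/r^2$. Choose $\eps>0$ with
$(4A+9B)\eps\le b^2/100$, and let $f$ be given by Lemma~\ref{round}.

For large $\C\supseteq\C_0$ and $g\in e\M(1-e)$ define
\[
 F(\C,g)=\la x-g,x-g\ra_{\xi_0}+A\,\beta(\omega_g;\C)
         +B\,\|\xi_0-\Pi_\C\xi_0\|^2 .
\]
Its infimum lies in $[0,1]$. Choose $(\C,g)$ with $F(\C,g)<\inf F+b^2f/24$.
Then $F(\C,g)\le2$. So $\beta(\omega_g;\C)\le b/4$, and $\xi=\Pi_\C\xi_0$
satisfies $\|\xi-\xi_0\|\le r$.

Apply Lemma~\ref{round}. For each outcome let $\C_1$ be given by
Lemma~\ref{refine} with tolerance $\eps f$, and put
$g_1=g+\frac b6\,ey(1-e)$. We estimate the three terms of $\Ex F(\C_1,g_1)$. By
part (i) of Lemma~\ref{round},
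\[
 \mathrm{Re}\,\la\hat y,x-g\ra_{\xi_0}\ge b-2r-b/4\ge b/2 .
\]
The map $y\mapsto ey(1-e)$ is an orthogonal projection for
$\la\cdot,\cdot\ra_{\xi_0}$ which fixes $x-g$. So by part (ii),
\[
 \Ex\la x-g_1,x-g_1\ra_{\xi_0}
 \le\la x-g,x-g\ra_{\xi_0}-\frac{b^2f}6+\frac{b^2f}{12}.
\]
By part (iii) and Lemma~\ref{refine},
\begin{align*}
 \Ex\beta(\omega_{g_1};\C_1)
 &\le\beta(\omega_g;\C)+\Ex\|\omega_y-\kappa\|+\Ex\beta(\kappa^e;\C_1)\\
 &\le\beta(\omega_g;\C)+(4\eps+2r)f .
\end{align*}
Finally, $\xi_0-\xi$ is orthogonal to $\xi-\Pi_{\C_1}\xi$, so
\[
 \Ex\|\xi_0-\Pi_{\C_1}\xi_0\|^2\le\|\xi_0-\xi\|^2+9\eps f .
\]
Adding, we get
\[
 \Ex F(\C_1,g_1)\le F(\C,g)-b^2f\Big(\frac1{12}-\frac2{100}\Big)<\inf F,
\]
which is impossible.
\end{proof}

\begin{Corollary}\label{flat}
Let $\Omega\subseteq\M_*$ be a finite set of functionals vanishing at $1$, and
let $\eps>0$. There is a partition $\C$ with $\beta(\omega;\C)<\eps$ for all
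$\omega\in\Omega$.
\end{Corollary}

\begin{proof}
By Popa's flatness theorem, \eqref{pave} and Lemma~\ref{dil}(i), there is a
large partition $\C_0$ with $\|\omega\circ\Pi_{\C_0}\|<\eps/2$ for all
$\omega\in\Omega$. Apply Lemma~\ref{kill} with any faithful unit vector
commuting with $\C_0$.
\end{proof}

\begin{Theorem}\label{masa}
Every non-injective factor $\M$ with separable predual has a masa which is
maximal injective in $\M$ and is the range of a faithful normal conditional
expectation.
\end{Theorem}

\begin{proof}
Suppose first that $\M$ is infinite. Fix a faithful unit vector $\xi_1$ and a
dense sequence $(\omega_i)$ in $\M_*$. Starting from $\C_1=\mathbb C$, we
construct increasing large partitions $\C_n$. Write $\xi_n=\Pi_{\C_n}\xi_1$.

Given $\C_n$, choose $a_n\in\M$ with $\|a_n\xi_n-\xi_1\|<1/n$, and put
$\eps_n=2^{-n}(1+\max_{m\le n}\|a_m\|)^{-1}$. Apply Lemma~\ref{good} in the
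corner of each atom. We get a masa containing $\C_n$ which commutes with a
vector at distance less than $\eps_n$ from $\xi_n$. By \eqref{pave} and
Lemma~\ref{dil}(i), there is a large partition $\D\supseteq\C_n$ with
\[
 \|\xi_n-\Pi_\D\xi_n\|<\eps_n,\qquad
 \|\omega_i\circ\Pi_\D\|<\|\omega_i|_\D\|+1/n\quad(i\le n).
\]
Lemma~\ref{kill}, applied to $\D$ and $\Pi_\D\xi_n$, gives
$\C_{n+1}\supseteq\D$ with
\[
 \|\xi_{n+1}-\xi_n\|<2\eps_n,\qquad
 \beta(\omega_i;\C_{n+1})<\|\omega_i|_{\C_{n+1}}\|+2/n\quad(i\le n).
\]
By Corollary~\ref{test}, the abelian algebra $\BB$ generated by the $\C_n$ is
maximal injective. In particular it is a masa. The vector
$\xi_\infty=\lim\xi_n$ lies in the cone and commutes with $\BB$. It is cyclic,
since $a_n\xi_\infty\to\xi_1$. So $\BB$ lies in the centralizer of a faithful
normal state, and Takesaki's theorem provides the expectation.

If $\M$ is of type $II_1$, construct $\BB$ in $\M\otime\B(\ell^2)$. It is
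diffuse and contains the spectral projections of the density of the state. So
it contains a projection $p$ of trace one. Then $\BB p$ is maximal injective in
the corner of $p$, which is isomorphic to $\M$.
\end{proof}

A masa is generated by one self-adjoint operator, so we obtain the following.

\begin{Corollary}
A factor with separable predual is injective if and only if each of its
self-adjoint operators lies in an injective subfactor.
\end{Corollary}

\section{Arbitrary diffuse injective subalgebras}

\begin{Lemma}\label{central}
Let $\BB$ be diffuse and injective, and let $t_1,\dots,t_m>0$ have sum $1$.
Given finitely many $\rho\in\BB_*$ and $\eps>0$, there are projections
$q_1,\dots,q_m\in\BB$ with sum $1$ such that $\|q_j\rho-\rho q_j\|<\eps$ and
$|\rho(q_j)-t_j\rho(1)|<\eps$ for all these $\rho$ and all $j$.
\end{Lemma}

\begin{proof}
The algebra $\BB$ is the direct sum of an algebra with diffuse center and
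countably many injective factors not of type $I$. It suffices to treat each
summand. In the first, Lyapunov's convexity theorem gives central projections
which satisfy the conditions exactly. Each of the factors is isomorphic to its
tensor product with $\R$, by the classification of injective factors
\cite{Co2,Ha3,Ta}. Write $\R$ as an infinite tensor power of itself, and take
projections of traces $t_j$ in a sufficiently distant tensor factor.
\end{proof}

We can now prove the main result.

\begin{Theorem}\label{main}
Let $\M$ be a non-injective factor of type $II_\infty$ or $III$, and let $\BB$
be a diffuse injective von Neumann algebra, both with separable predual. Then
$\pi(\BB)$ is maximal injective in $\M$ for all $\pi$ in a dense $G_\delta$
subset of the nonempty Polish space $\Emb(\BB,\M)$. Conversely, every maximal
injective subalgebra of $\M$ is diffuse.
\end{Theorem}

\begin{proof}
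For $\omega\in\M_*$ and $\eps>0$, let $U(\omega,\eps)$ be the set of
$\pi\in\Emb(\BB,\M)$ for which some partition $\D\subseteq\BB$ satisfies
\[
 \beta(\omega;\pi(\D))<\|\omega\circ\pi\|+\eps .
\]
This set is open by Lemma~\ref{beta}(iii). By Corollary~\ref{test} and Baire's
theorem, it is enough to prove that it is dense. Fix $\pi\in\Emb(\BB,\M)$, a
finite set $\Omega\subseteq\M_*$ containing $\omega$, and $0<\delta<\eps/6$.

As $\BB$ is semidiscrete, there are normal unital completely positive maps
$\alpha:\BB\to M_n(\mathbb C)$ and $\theta:M_n(\mathbb C)\to\BB$ with
$\|\rho\pi\theta\alpha-\rho\pi\|<\delta$ for $\rho\in\Omega$. Apply
Lemma~\ref{dil}(ii) to $\pi\theta$. We get a decomposition
$\M=M_n(\mathbb C)\otimes\M_1$ in which the restriction $\rho_0$ of each
$\rho\in\Omega$ to $M_n(\mathbb C)$ satisfies
$\|\rho_0-\rho\pi\theta\|<\delta$. Thus
\begin{equation}\label{a}
 \|\rho_0\alpha-\rho\pi\|<2\delta,\qquad\|\omega_0\|<\|\omega\pi\|+\delta .
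\end{equation}

Let $\chi$ be a faithful normal state on $\M_1\cong\M$. Then
$\rho-\rho_0\otimes\chi=\sum_{i,l}e^{il}\otimes\rho_{il}$, where the $e^{il}$
are the matrix entry functionals and $\rho_{il}(1)=0$. For a partition
$\C\subseteq\M_1$, writing out the matrix entries of the columns shows that
$\beta(e^{il}\otimes\rho_{il};1\otimes\C)\le\beta(\rho_{il};\C)$. So
Corollary~\ref{flat} gives $\C$, with atoms $c_1,\dots,c_m$, such that
\begin{equation}\label{b}
 \beta(\rho-\rho_0\otimes\chi;1\otimes\C)<\delta\qquad(\rho\in\Omega).
\end{equation}

Apply Lemma~\ref{central} to the matrix entries of $\alpha$, with
$t_j=\chi(c_j)$ and a very small tolerance. Then $\alpha(q_j)$ is close to
$t_j1$, hence invertible, and we may define
\[
 \Theta(x)=\sum_j\alpha(q_j)^{-1/2}\alpha(q_jxq_j)\alpha(q_j)^{-1/2}
 \otimes c_j\qquad(x\in\BB).
\]
This map is normal, unital and completely positive, and
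$\Theta(q_j)=1\otimes c_j$. The map $(\mathrm{id}\otimes\chi)\Theta$ is close
in norm to $\sum_j\alpha(q_j\cdot q_j)$, and hence to $\alpha$. So we may
assume $\|(\rho_0\otimes\chi)\Theta-\rho_0\alpha\|<\delta$ for $\rho\in\Omega$.
The range of $\Theta$ lies in the injective algebra $M_n(\mathbb C)\otimes\C$.
On this algebra $\rho-\rho_0\otimes\chi$ has norm less than $\delta$, by
\eqref{b} and Lemma~\ref{beta}(ii). With \eqref{a} and \eqref{b} we obtain
\[
 \|\rho\Theta-\rho\pi\|<4\delta\quad(\rho\in\Omega),\qquad
 \beta(\omega;1\otimes\C)<\|\omega\pi\|+2\delta<\|\omega\Theta\|+\eps .
\]

By Lemma~\ref{dil}(ii) there are embeddings $\pi_\nu\to\Theta$. The projections
$\pi_\nu(q_j)$ converge weakly, hence strongly, to the projections
$1\otimes c_j$. By Lemma~\ref{beta}(iii), for large $\nu$ we have
$\pi_\nu\in U(\omega,\eps)$ and $\|\rho\pi_\nu-\rho\pi\|<4\delta$ for all
$\rho\in\Omega$. This proves density.

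For the converse, suppose that an injective subalgebra of $\M$ has a minimal
projection. It then has a type $I$ factor $\N$ as a direct summand, with unit
$z$, say. Since $\M$ is diffuse, $\N'\cap z\M z$ contains a nontrivial
projection. Adjoining it gives a strictly larger injective algebra.
\end{proof}

An injective algebra $\AA\supseteq\N$ is a \emph{minimal injective extension}
of $\N$ if no proper injective von Neumann subalgebra of $\AA$ contains $\N$.
In any faithful normal representation, this means that $\AA'$ is maximal
injective in $\N'$ \cite[1.3]{Fa}.

\begin{Corollary}\label{ext}
Let $\N$ be a non-injective factor with separable predual, of any type. A von
Neumann algebra $\AA$ with separable predual is isomorphic to a minimal
injective extension of $\N$ if and only if it is injective, diffuse and
properly infinite.
\end{Corollary}

\begin{proof}
An injective algebra containing $\N$ is properly infinite, because a finite
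direct summand would contain a copy of $\N$ as the range of a conditional
expectation. A minimal injective extension is diffuse, since its commutant in a
representation of infinite multiplicity is diffuse by Theorem~\ref{main}.

Conversely, represent $\N$ on $L^2(\N)\otimes\ell^2$, so that $\N'$ is a
non-injective infinite factor. By Theorem~\ref{main}, $\N'$ has a maximal
injective subalgebra $\BB\cong\AA^{op}$. Then $\BB'$ is a minimal injective
extension of $\N$, and so is properly infinite. Faithful normal representations
of $\AA^{op}$ on separable spaces with properly infinite commutants are
unitarily equivalent. Comparing with the standard representation gives
$\BB'\cong\AA$.
\end{proof}

\section{Concluding remarks}

\subsection{}
The bicentralizer theorem enters only through Lemma~\ref{good}, and only for
type $III_1$. It cannot be avoided in Theorem~\ref{masa}: by Houdayer and
Isono~\cite{HI}, a $III_1$ factor which has a masa with faithful normal
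expectation has trivial bicentralizer.

\subsection{}
The embeddings in Theorem~\ref{main} cannot in general be chosen with
expectation. For example, a subalgebra of type $III$ of a semifinite factor is
never the range of a normal conditional expectation. Theorem~\ref{masa}
suggests that maximality imposes no further restriction.

\medskip
\noindent{\bf Question 1:} Suppose that a diffuse injective algebra $\BB$
embeds with faithful normal expectation into a non-injective factor $\M$ of
type $III$. Is there such an embedding whose range is maximal injective?

\end{document}
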